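\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}[section]

\def\Ind#1#2{#1\setbox0=\hbox{$#1x$}\kern\wd0\hbox to 0pt{\hss$#1\mid$\hss}
\lower.9\ht0\hbox to 0pt{\hss$#1\smile$\hss}\kern\wd0}
\def\ind{\mathop{\mathpalette\Ind{}}}
\def\Notind#1#2{#1\setbox0=\hbox{$#1x$}\kern\wd0\hbox to 0pt{\mathchardef
\nn=12854\hss$#1\nn$\kern1.4\wd0\hss}\hbox to
0pt{\hss$#1\mid$\hss}\lower.9\ht0 \hbox to
0pt{\hss$#1\smile$\hss}\kern\wd0}
\def\nind{\mathop{\mathpalette\Notind{}}}
\def\thind{\ind^{\text{\th}}}
\def\nthind{\nind^{\text{\th}}}
\def\uth{\mathrm{U}^{\text{\th}}}

\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\dcl}{dcl}
\DeclareMathOperator{\bdd}{bdd}
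\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Cb}{Cb}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\SU}{SU}
\newcommand{\code}[1]{\ulcorner #1\urcorner}

\begin{document}

\title{Simple Superrosy Theories are Supersimple}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A simple theory carries two natural notions of independence, non-forking
and \th-independence. They are known to agree in stable and in
supersimple theories, and whenever stable forking or elimination of
hyperimaginaries holds. Each of the last two properties can fail.

We first describe \th-independence in an arbitrary simple theory: it is
non-forking modulo the hyperimaginaries that never add an imaginary to a
model. We then prove that the two notions agree on every definable set
whose types have ordinal $\uth$-rank. In particular, every simple
superrosy theory is supersimple. The two notions also agree for formulas
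whose finite conjunctions are low.

Finally, we construct a short simple theory with a type of SU-rank $2$
and $\uth$-rank $1$. So in these results the definable set cannot be
replaced by a complete type, and ``low'' cannot be replaced by ``short''.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}

Much of the geometry of a first order theory is carried by its
independence relations, and a simple theory comes with two of them. One
is non-forking. The other is the \th-independence of Onshuus
\cite{Ons}, which makes sense in the larger class of rosy theories.
Onshuus proved that the two agree in stable theories, in simple theories
with strong stable forking, and in supersimple theories, where
$\SU=\uth$. The supersimple case rests on the elimination of
hyperimaginaries due to Buechler, Pillay and Wagner \cite{BPW}. Ealy
\cite{Ealy} and Adler \cite{Adler} showed that elimination of
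hyperimaginaries always suffices, and Brower and Hill \cite{BH} showed
that weak elimination does. However, Freitag and Mutchnik \cite{FM} have
refuted the stable forking conjecture, and Chernikov \cite{Che} has found
a simple theory without elimination of hyperimaginaries. Neither example
separates the two relations: the first is supersimple and the second has
strong stable forking. We compare forking with \th-forking assuming
neither stable forking nor any elimination of hyperimaginaries.

In section 2 we show that, in every simple theory, $a\thind_AB$ holds
exactly when $\Cb(a/AB)$ is \emph{invisible} over $A$, meaning that it
makes no new imaginary algebraic over any model containing $A$ (theorem
\ref{char}). In section 3 we give a method for producing imaginaries. Its
first application extends the theorem of \cite{Ons} on stable formulas to
formulas whose finite conjunctions are low (theorem \ref{low}).

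Section 4 contains the main result (theorem \ref{main}). \emph{In a simple
theory, if all types in a definable set have ordinal $\uth$-rank, then
forking equals \th-forking on that set, and $\SU=\uth$ there.} Nothing
besides simplicity is assumed about the rest of the theory. Thus
supersimplicity, which is the hypothesis in \cite{Ons}, becomes a
conclusion. The proof does not use the theorem of \cite{BPW}, and it gives
a new proof of that theorem for finitary hyperimaginaries.

The natural class containing both the low and the supersimple theories is
the class of \emph{short} theories of Casanovas and Wagner \cite{CW}. In
section 5 we show that the equality does not extend to it: \emph{there is
a short theory with a complete type of SU-rank $2$ and $\uth$-rank $1$}
(theorem \ref{example}). The same type shows that the main result needs a
definable set. We do not decide whether the equality holds in all simple
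theories of finite weight, or in all $\omega$-categorical ones.

Several ideas are borrowed. The closures of sections 2 and 4 are variants
of the $\Sigma$-closure of \cite[section 3.5]{Wagner}, and analysing a
type in formulas of least rank is a standard device, which also underlies
\cite{BPW}. Section 3 builds on the argument of Buechler \cite{Bue} and
Shami \cite{Sha} for Lascar strong types in low theories. Section 5 adapts
the scheme of \cite{Che}, in which real numbers are coded by discrete
approximations.

\subsection{Notation and Conventions}

In sections 2 through 4, $T$ is a complete simple theory with monster
model $\mathcal C=\mathcal C^{eq}$. A finite tuple of imaginaries counts as
an imaginary, and $\code Z$ is the canonical parameter of a definable set
$Z$. Unless we say otherwise, parameter sets are small sets of
hyperimaginaries. The closures $\dcl$ and $\bdd$ are taken among
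hyperimaginaries, and are small up to interdefinability. We write
$\acl(B)$ for the set of imaginaries in $\bdd(B)$. A \emph{model over $B$}
is a model $M$ with $B\subseteq\dcl(M)$.

We use the forking calculus for hyperimaginaries
\cite{HKP,Wagner,Cas}. A formula $\phi(x,d)$ does not fork over $B$ if it
has a solution $a$ with $a\ind_Bd$. The type $\tp(a/B)$ is \emph{Lascar
strong} if it implies $\tp(a/\bdd(B))$. We need the following facts.

\begin{enumerate}
\item \emph{Independence theorem:} If $C_1\ind_BC_2$, $a_i\ind_BC_i$ and
$a_1\equiv_{\bdd(B)}a_2$, there is $a\ind_BC_1C_2$ with
$a\equiv_{\bdd(B)C_i}a_i$ for $i=1,2$.

\item \emph{Kim's lemma:} $\phi(x,d)$ does not fork over $B$ if and only
if it is consistent along some, equivalently every, Morley sequence over
$B$ starting with $d$.

\item \emph{Canonical bases:} The canonical base $e=\Cb(a/B)$ of
$\tp(a/\bdd(B))$ lies in $\bdd(B)$ and in the definable closure of every
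Morley sequence in that type. We have $a\ind_eB$, and $\tp(a/e)$ is Lascar
strong. An automorphism fixing $a$ and preserving $\bdd(B)$ setwise fixes
$e$.

\item \emph{Type-definability:} If $F\in\dcl(m)$, the condition
``$aF'\equiv mF$ and $a\ind_{F'}d$'' is type-definable. (It says that $a$
starts a $d$-indiscernible sequence with the same type as a fixed Morley
sequence in $\tp(m/F)$, and that $F'$ corresponds to $a$.)
\end{enumerate}

All parameters in statements about \th-forking are imaginaries. Recall
that $\delta(x,b)$ strongly divides over $C$ if $b\notin\acl(C)$ and the
formulas $\delta(x,b')$, $b'\equiv_Cb$, are $k$-inconsistent for some $k$.
A formula \th-forks over $A$ if it implies a finite disjunction of
formulas, each strongly dividing over some extension $Ac$ of $A$. By
\cite{Ons}, in a simple theory $\thind$ is symmetric and transitive, has
extension and finite character, and is implied by $\ind$. Moreover
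$a\thind_AB$ implies $\acl(aA)\thind_AB$ and
$\acl(aA)\cap\acl(AB)=\acl(A)$. We have $\uth(a/A)<\infty$ exactly when
there is no infinite chain $A\subseteq B_0\subseteq B_1\subseteq\cdots$
with $a\nthind_{B_i}B_{i+1}$ for all $i$.

\section{\th-Forking and Invisible Hyperimaginaries}

\subsection{Definitions}

We will work modulo several classes of hyperimaginaries, so we begin with
the properties they share.

\begin{definition}
A \emph{closure} assigns to each set $B$ a class
$\cl(B)\supseteq\bdd(B)$ of hyperimaginaries, invariantly under
automorphisms, in such a way that
\begin{enumerate}
\item[(i)] if $B\subseteq\cl(C)$ then $\cl(B)\subseteq\cl(C)$;
\item[(ii)] if $e\in\cl(BC)$ and $e\ind_BC$ then $e\in\cl(B)$.
\end{enumerate}
We write $a\ind^{\cl}_BC$ if $a\ind_{BD}C$ for some small
$D\subseteq\cl(B)$. We write $a\ind_B\cl(C)$ if $a\ind_BD$ for every small
$D\subseteq\cl(C)$.
\end{definition}

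For example, $\bdd$ is a closure. The relation $\ind^{\cl}$ is symmetric,
is implied by $\ind$, and passes from $a$ to any element of $\bdd(aB)$.

\begin{definition}
A hyperimaginary $e$ is \emph{invisible over $B$} if $\acl(eM)=M$ for
every model $M$ over $B$. The class of all such $e$ is $\inv(B)$.
\end{definition}

\subsection{First Results}

\begin{lemma}\label{closure}
Let $\cl$ be a closure and $\pi=\bdd(aB)\cap\cl(B)$.
\begin{enumerate}
\item \emph{Foreignness:} If $a\ind_\pi C$ then $a\ind_\pi\cl(BC)$.
\item \emph{Choice of base:} $a\ind^{\cl}_BC$ if and only if
$a\ind_\pi C$.
\item \emph{Transitivity:} $a\ind^{\cl}_BCC'$ if and only if
$a\ind^{\cl}_BC$ and $a\ind^{\cl}_{BC}C'$.
\item \emph{Reflexivity:} If $a\in\cl(BC)$, then $a\ind^{\cl}_BC$ if and
only if $a\in\cl(B)$.
\item If $a\ind_B\cl(B)$ and $a\ind^{\cl}_BC$, then $a\ind_B\cl(BC)$.
\end{enumerate}
\end{lemma}

\begin{proof}
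\emph{1)} Let $D\subseteq\cl(BC)$, let $e=\Cb(CD/a\pi)$, and let
$(C_iD_i)_{i<\omega}$ be a Morley sequence in $\tp(CD/\bdd(a\pi))$. Then
$e\in\cl(\pi C_{<\omega})$. The $C_i$ are independent over $a\pi$ and
$C_i\ind_\pi a$, so $C_{<\omega}\ind_\pi a$. Hence $e\in\cl(\pi)=\cl(B)$
by (ii). So $e\in\pi$ and $CD\ind_\pi a$.

\emph{2)} Suppose $a\ind_{BD}C$ with $D\subseteq\cl(B)$. Since
$\pi\subseteq\bdd(aB)$ we have $a\ind_{\pi D}C$, and $a\ind_\pi D$ by (1).
So $a\ind_\pi C$. For the converse take $D=\pi$.

\emph{3)} Left to right is clear. Suppose $a\ind_\pi C$ and
$a\ind_{BCD}C'$ with $D\subseteq\cl(BC)$. Then $a\ind_{\pi CD}C'$, and
$a\ind_\pi CD$ by (1). So $a\ind_\pi CC'$.

\emph{4)} One direction is (ii) followed by (i). For the other take $D=a$.

\emph{5)} Here $\pi=\bdd(B)$, so (2) and (1) apply.
\end{proof}

\begin{lemma}\label{trace}
Let $c$ be an imaginary and suppose the class $\cl(B)$ is invariant over
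$c$. Then there is $g\in\dcl(c)\cap\cl(B)$ such that $c\ind_g\cl(B)$ and
$\tp(c/g)$ is Lascar strong.
\end{lemma}

\begin{proof}
Let $\pi=\bdd(c)\cap\cl(B)$. If $D\subseteq\cl(B)$, a Morley sequence in
$\tp(D/\bdd(c))$ lies in $\cl(B)$, so $\Cb(D/c)\in\pi$. Thus
$c\ind_\pi\cl(B)$. Take $g=\Cb(c/\pi)$. It lies in $\dcl(c)$ because $\pi$
is invariant over $c$.
\end{proof}

We call this $g$ the \emph{trace of $\cl(B)$ on $c$}.

\begin{lemma}\label{invclosure}
$\inv$ is a closure, and every imaginary in $\inv(B)$ lies in $\acl(B)$.
\end{lemma}

\begin{proof}
An imaginary $c\in\inv(B)$ lies in every model $M$ over $B$. Taking
$M\ind_Bc$ gives the second statement. Clearly
$\bdd(B)\subseteq\inv(B)\subseteq\inv(BC)$.

For (i) we first note that
\begin{equation}\label{twostep}
\text{if }\acl(bM)=M\text{ and }e\in\inv(bM),\text{ then }\acl(ebM)=M.
\end{equation}
Indeed, any $c\in\acl(ebM)$ is invisible over $bM$, so it lies in
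$\acl(bM)$. Now let $B\subseteq\inv(C)$ and let $M$ be a model over $C$.
By \eqref{twostep} and induction, $\acl(B_0M)=M$ for all finite
$B_0\subseteq B$. By compactness $\acl(BM)=M$. One more use of
\eqref{twostep} gives $\acl(eM)=M$ for every $e\in\inv(B)$.

For (ii) let $e\in\inv(BC)$ with $e\ind_BC$, let $M$ be a model over $B$,
and let $c\in\acl(eM)$. Moving $C$ over $Be$ we may assume
$C\ind_{Be}M$. Then $C\ind_BeM$, so $c\ind_MC$. But $c$ is invisible over
$MC$, so $c\in\acl(MC)$. Hence $c\in M$.
\end{proof}

\subsection{A description of \th-independence}

\begin{theorem}\label{char}
Let $A,B$ be sets of imaginaries and $a$ a tuple of imaginaries. The
following are equivalent.
\begin{enumerate}
\item $a\thind_AB$.
\item $\Cb(a/AB)$ is invisible over $A$.
\item $a\ind^{\inv}_AB$.
\end{enumerate}
Forking and \th-forking agree over $A$ if and only if $\inv(A)=\bdd(A)$.
\end{theorem}

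\begin{proof}
$(1\Rightarrow2)$ Let $e=\Cb(a/AB)$ and let $M\supseteq A$ be a model.
Take a Morley sequence $I=(a_i)$ in $\tp(a/\bdd(AB))$ with
$I\ind_{AB}M$. By transitivity $a_i\thind_ABa_{<i}$, so $I\thind_AB$ by
induction. Therefore $I\thind_ABM$ and $I\thind_MB$. It follows that
$\acl(eM)\subseteq\acl(IM)\cap\acl(BM)=M$.

$(2\Rightarrow3)$ We have $a\ind_{Ae}B$ for $e=\Cb(a/AB)$.

$(3\Rightarrow1)$ Suppose $\tp(a/AB)$ implies a finite disjunction of
formulas $\delta_j(x,b_j)$ strongly dividing over $Ac_j$. Moving the
parameters over $AB$, we may assume $a\ind_{AB}(b_jc_j)_j$. Then
$a\ind^{\inv}_Ab_jc_j$, and so $b_j\ind^{\inv}_{Ac_j}a$, for all $j$. For
some $j$ we have $\models\delta_j(a,b_j)$, whence
$b_j\in\acl(aAc_j)\setminus\acl(Ac_j)$. This contradicts lemmas
\ref{closure}(4) and \ref{invclosure}.

If $\inv(A)=\bdd(A)$, condition (3) says $a\ind_AB$. If instead
$e\in\inv(A)\setminus\bdd(A)$, take representatives $a,b$ of $e$ with
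$a\ind_{Ae}b$. Then $a\thind_Ab$ and $a\nind_Ab$.
\end{proof}

\section{Producing Imaginaries}

To show that a hyperimaginary is not invisible we have to find an imaginary
that depends on it. We will obtain one as the code of a relation which is
type-definable together with its negation.

\subsection{Codes}

\begin{lemma}\label{code}
Let $Y$ be type-definable over a set $A$ of imaginaries, and let
$X\subseteq Y$ be relatively definable and invariant over $Ae$. Then
$X=Y\cap W$ for a definable set $W$ with $\code W\in\dcl(Ae)$.
\end{lemma}

\begin{proof}
Write $e=u/E$. Adding dummy coordinates to $u$, we may assume that
$\theta(y,u)$ defines $X$ in $Y$. If $u',u''\models\tp(u/A)$ are
$E$-equivalent, then $\theta(y,u')$ and $\theta(y,u'')$ agree on $Y$. By
compactness there is one $A$-definable $Y_0\supseteq Y$ on which they
agree for all such $u',u''$. Take $W=Y_0\cap\theta(\mathcal C,u)$.
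\end{proof}

\begin{lemma}\label{connected}
Let $Y$ be the set of imaginaries realizing a Lascar strong type over $F$,
and let $G\subseteq\inv(F)$. A relatively definable $X\subseteq Y$ which is
invariant over $FG$ is either empty or equal to $Y$.
\end{lemma}

\begin{proof}
Let $M$ be any model over $F$. By lemma \ref{code}, $X$ is relatively
definable over an imaginary in $\dcl(MG)$, hence over $M$. By the
independence theorem, two elements of $Y$ which are independent over $F$
have the same type over some such $M$. So both or neither lie in $X$. Any
two elements of $Y$ are independent from a third one.
\end{proof}

\subsection{Compatible pairs}

Fix an imaginary $m$ and $F\in\dcl(m)$ such that $\tp(m/F)$ is Lascar
strong and $m\ind_F\inv(F)$. Fix also a formula $\zeta(y,m)$ which does not
fork over $F$. Let $P$ be the set of conjugates of $m$, and for $a\in P$
define $F_a$ by $aF_a\equiv mF$.

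A pair $(a,b)\in P^2$ is \emph{generic} if $a\ind_{F_a}b$ and
$b\ind_{F_b}a$. We say that it lies \emph{above} $(F_a,F_b)$. There is a
generic pair above any two conjugates $F',F''$ of $F$: choose
$a\ind_{F'}F''$ and then $b\ind_{F''}a$. A generic pair is
\emph{compatible} if $\zeta(y,a)\wedge\zeta(y,b)$ does not fork over
$F_aF_b$.

\begin{theorem}\label{pairs}
Suppose that
\begin{enumerate}
\item[(a)] $\inv(F_a)=\inv(F_b)$ whenever $a,b\in P$ and
$\zeta(y,a)\wedge\zeta(y,b)$ is consistent;
\item[(b)] there is $K$ such that a generic pair $(a,b)$ is compatible
whenever $\bigwedge_{i<K}\zeta(y,a_i)\wedge\zeta(y,b_i)$ is consistent for
some Morley sequence $(a_ib_i)_{i<\omega}$ over $F_aF_b$ starting with
$ab$.
\end{enumerate}
Then there is an imaginary $c\in\dcl(F)$ such that, for every
$m'\equiv_cm$, all generic pairs above $(F,F_{m'})$ are compatible.
\end{theorem}

\begin{proof}
A sequence $(a_ib_i)$ in $P^2$ is a Morley sequence over $F_{a_0}F_{b_0}$
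with generic first pair if and only if it is indiscernible,
$F_{a_i}$ and $F_{b_i}$ do not depend on $i$, and for all $i$
\[
a_i\ind_{F_{a_i}}a_{<i}b_{\leq i},\qquad
b_i\ind_{F_{b_i}}a_{\leq i}b_{<i}.
\]
These conditions are type-definable. By Kim's lemma, a generic pair is
compatible if and only if it starts such a sequence along which
$\zeta\wedge\zeta$ is consistent. By (b), it is incompatible if and only if
it starts one whose first $K$ instances are inconsistent. So the
compatible and the incompatible generic pairs both form type-definable
sets.

\begin{claim}
If $(a,b)$ is compatible, so is every generic pair above $(F_a,F_b)$.
\end{claim}

\begin{proof}
Let $G=\bdd(F_aF_b)$. By (a), $G\subseteq\inv(F_a)=\inv(F_b)$. Let
$Y=\{a'\in P:F_{a'}=F_a\}$, the set of realizations of $\tp(a/F_a)$. Every
$a'\in Y$ is independent from $G$ over $F_a$, and likewise on the side of
$b$. Hence a pair $(a',b')$ above $(F_a,F_b)$ is generic if and only if
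$a'\ind_Gb'$. By the independence theorem, its compatibility then depends
only on $\tp(a'/G)$ and $\tp(b'/G)$.

Let $X$ be the set of $a'\in Y$ which form a compatible pair with some
$b'\equiv_Gb$. Then $Y\setminus X$ consists of those which form an
incompatible generic pair with some $b'\equiv_Gb$. Both sets are
type-definable, so $X$ is relatively definable in $Y$. It is invariant
over $G$ and contains $a$, so $X=Y$ by lemma \ref{connected}. Thus we may
change $\tp(a/G)$ freely. By symmetry we may then change $\tp(b/G)$.
\end{proof}

For $a,b\in P$ let $\Theta(a,b)$ say that the generic pairs above
$(F_a,F_b)$ are compatible. By the claim, both $\Theta$ and its negation
are type-definable on $P^2$. So $\Theta(m,P)$ is a relatively definable
subset of $P$, and it is invariant over $F$. By lemma \ref{code} it is
invariant over an imaginary $c\in\dcl(F)$. It contains $m$, by the
independence theorem and because $\zeta(y,m)$ does not fork over $F$.
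Hence it contains every $m'\equiv_cm$.
\end{proof}

\subsection{Low formulas}

A formula $\phi(x,y)$ is \emph{low} if there is $K$ such that, along any
indiscernible sequence of parameters, its instances are either consistent
or $K$-inconsistent. Stable formulas are low and are closed under
conjunction, so the next theorem applies to them.

\begin{theorem}\label{low}
Suppose $\phi(x,y_1)\wedge\dots\wedge\phi(x,y_n)$ is low for every $n$.
Then $\phi(x,b)$ forks over a set $A$ of imaginaries if and only if it
\th-forks over $A$.
\end{theorem}

\begin{proof}
Name $A$ by constants, and suppose that $\phi(x,b)$ forks but does not
\th-fork over $\emptyset$. Let $(b_i)$ be a Morley sequence in $\tp(b)$.
By Kim's lemma there is a largest $k\geq1$ such that
$\zeta(x,m)=\bigwedge_{i<k}\phi(x,b_i)$ does not \th-fork, where
$m=b_0\dots b_{k-1}$.

Let $F$ be the trace of $\inv(\emptyset)$ on $m$. By theorem \ref{char}
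and lemma \ref{closure}(5), $\zeta(x,m)$ does not fork over $F$. In
theorem \ref{pairs}, condition (a) holds because
$\inv(F_a)=\inv(\emptyset)$ for all $a$, and (b) holds by lowness. The
resulting $c$ is invisible over $\emptyset$, hence algebraic. So
$m'=b_k\dots b_{2k-1}$ satisfies $m'\equiv_cm$. As $m\ind m'$, the pair
$(m,m')$ is generic, and therefore compatible. By theorem \ref{char},
$\zeta(x,m)\wedge\zeta(x,m')$ does not \th-fork, against the choice of
$k$.
\end{proof}

\section{Superrosy Sets}

\begin{definition}
An $A$-definable set $D$ is \emph{superrosy} (over $A$) if
$\uth(a/A)<\infty$ for every $a\in D$. We write $\mathcal S$ for the union
of the $\emptyset$-definable sets, in all sorts, which are superrosy over
$\emptyset$.

A hyperimaginary $f$ is \emph{eliminable} if $f\in\dcl(\acl(f))$. A
\emph{bad pair} is a pair $(x,f)$ such that $x\in\mathcal S$,
$f\in\dcl(x)$ and $f$ is not eliminable.
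\end{definition}

An eliminable $f$ is interdefinable with a set of imaginaries, namely the
codes of the finite orbits over $f$ of the elements of $\acl(f)$ (see
\cite{LP}). Our aim is to show that there are no bad pairs. We will do so
by applying theorem \ref{pairs} to a minimal counterexample, where
minimality takes the place of lowness.

\subsection{A rank for definable sets}

For non-empty definable sets write $Z'\prec Z$ if $Z'\subseteq Z$ and $Z'$
\th-forks over $\code Z$. Let $\rk$ be the foundation rank of $\prec$. It
is a form of the global \th-rank of \cite{EO}.

\begin{lemma}\label{rank}
\mbox{}
\begin{enumerate}
\item $\mathcal S$ is closed under finite tuples and under $\acl$.
\item If $x\in\mathcal S$, there is no infinite chain
$B_0\subseteq B_1\subseteq\cdots$ of sets of hyperimaginaries with
$x\nind^{\inv}_{B_i}B_{i+1}$ for all $i$.
\item A non-empty definable subset $Z$ of a $\emptyset$-definable
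superrosy set has $\rk(Z)<\infty$.
\item Suppose $Z$ is $C$-definable, $\rk(Z)<\infty$, $z\in Z$ and
$z\nthind_CC'$. Then $z$ lies in a $CC'$-definable $Z'\subseteq Z$ with
$\rk(Z')<\rk(Z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{1)} If $xy\nthind_{B_i}B_{i+1}$, then $x\nthind_{B_i}B_{i+1}$ or
$y\nthind_{xB_i}B_{i+1}$. So a product of superrosy sets is superrosy. If
$c\in\acl(x)$ and $x\in D$, then $c$ lies in a $\emptyset$-definable set
each of whose elements is algebraic over an element of $D$. A \th-forking
chain for the former element is one for the latter.

\emph{2)} Given such a chain, choose a model $M_0$ over $B_0$ with
$M_0\ind_{B_0}xB_{<\omega}$, and models $M_{i+1}$ over $M_iB_{i+1}$ with
$M_{i+1}\ind_{M_iB_{i+1}}xB_{<\omega}$. By induction
$M_i\ind_{B_i}xB_{<\omega}$. Transitivity and theorem \ref{char} give
$x\nthind_{M_i}M_{i+1}$ for all $i$, a contradiction.

\emph{3)} Otherwise there are $Z=Z_0\succ Z_1\succ\cdots$, all of rank
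$\infty$. Writing $c_i=\code{Z_i}$, we may choose them with
$c_{i+1}\ind_{c_i}c_{<i}$. Take $z\in\bigcap_iZ_i$. Since
$z\nthind_{c_i}c_{i+1}$, transitivity gives
$z\nthind_{c_{\leq i}}c_{i+1}$ for all $i$, a contradiction.

\emph{4)} Intersect $Z$ with a formula in $\tp(z/CC')$ which \th-forks over
$C$, and therefore over $\code Z$.
\end{proof}

\begin{definition}
Let $\alpha$ be an ordinal and $b$ an imaginary. We say that $b$ is
\emph{$\alpha$-foreign over $B$} if
\begin{enumerate}
\item $b\ind_B\inv(B)$, and
\item $b\ind_Mz$ whenever $M$ is a model over $B$, $b\ind_BM$, and $z$ lies
in an $M$-definable set of rank less than $\alpha$.
\end{enumerate}
Let $\cl_\alpha(B)$ be the class of all $e$ such that $b\ind_Ce$ whenever
$C\supseteq B$ and $b$ is $\alpha$-foreign over $C$.
\end{definition}

\begin{lemma}\label{clalpha}
$\cl_\alpha$ is a closure. The class $\cl_\alpha(B)$ contains $\inv(B)$,
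and it contains all elements of any definable set $Z$ with
$\code Z\in\dcl(B)$ and $\rk(Z)<\alpha$.
\end{lemma}

\begin{proof}
By lemma \ref{closure}(5), being $\alpha$-foreign is preserved by
non-forking extensions. For (i), let $B\subseteq\cl_\alpha(C)$ and let $b$
be $\alpha$-foreign over $C'\supseteq C$. Adding the elements of $B$ one
at a time and using finite character, we get $b\ind_{C'}B$. If
$e\in\cl_\alpha(B)$ then $b\ind_{C'B}e$, so $b\ind_{C'}e$.

For (ii), let $e\in\cl_\alpha(BD)$ with $e\ind_BD$, and let $b$ be
$\alpha$-foreign over $C\supseteq B$. Moving $D$ over $Be$ we may assume
$D\ind_BeCb$. Then $b\ind_CD$ and $b\ind_{CD}e$, so $b\ind_Ce$.

The inclusion of $\inv(B)$ is clear. If $z\in Z$ and $b$ is
$\alpha$-foreign over $C\supseteq B$, take a model $M$ over $C$ with
$b\ind_CM$. Then $b\ind_Mz$, so $b\ind_Cz$.
\end{proof}

We write $\ind^\alpha$ for $\ind^{\cl_\alpha}$. By theorem \ref{char}, it
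is implied by $\thind$.

\subsection{Locating a hyperimaginary}

Let $x\in\mathcal S$ and $f\in\dcl(x)$. We regard $f$ as the class of $x$
under a type-definable equivalence relation $E$ on $\tp(x)$, and write
$Y_{f'}$ for the class corresponding to a conjugate $f'$ of $f$.

Each symmetric formula $\epsilon(y,y')$ over $\emptyset$ implied by $E$
gives a relation $U$ on the conjugates of $f$, where $U(f',f'')$ means that
$\epsilon$ holds on all of $Y_{f'}\times Y_{f''}$. We call these relations
\emph{entourages}. They are invariant, reflexive and symmetric, and have
type-definable complements. They are closed under finite intersections,
and their common intersection is equality. By compactness, for each
entourage $U$ there is an entourage $V$ with $V\circ V\subseteq U$.

Given a relation $V$, we say that $B$ \emph{$V$-locates $f$} if any two
conjugates of $f$ over $B$ are $V$-related. If $U$ is an entourage and a
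set of imaginaries $U$-locates $f$, then by compactness some finite tuple
from it does. So $f$ is eliminable if and only if, for every entourage
$U$, some element of $\acl(f)$ $U$-locates $f$.

\begin{lemma}\label{local}
There is an entourage $U_0$ such that $U_0(f',f'')$ implies
$\inv(f')=\inv(f'')$.
\end{lemma}

\begin{proof}
Let $Z\supseteq Y_f$ be a definable set of least rank. This rank is an
ordinal by lemma \ref{rank}(3), and by conjugation no definable set of
smaller rank contains any $Y_{f'}$. By compactness there is an entourage
$U_0$ such that $U_0(f,f')$ implies $Y_{f'}\subseteq Z$.

Suppose $U_0(f,f')$ and $f'\notin\inv(f)$. Moving $f'$ over $f$ we may
assume $f'\ind_f\code Z$, so $f'\notin\inv(f\code Z)$. Take a model $M$
over $f\code Z$ and $c\in\acl(f'M)\setminus M$. Then $c\in\acl(yM)$ for
all $y\in Y_{f'}$. By compactness the same holds for all $y$ in an
$Mc$-definable set $Z'$ with $Y_{f'}\subseteq Z'\subseteq Z$. No element
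of $Z'$ is \th-independent from $c$ over $M$. So $Z'$ \th-forks over $M$,
and $Z'\prec Z$, a contradiction. The lemma follows by symmetry and
invariance.
\end{proof}

\begin{lemma}\label{locate}
Let $V$ be an invariant symmetric relation, and let $c$ be an imaginary
which $V$-locates $f$. Suppose $\cl(B)$ contains $f$ and is invariant over
$c$. Then the trace $g$ of $\cl(B)$ on $c$ $(V\circ V)$-locates $f$. In
particular, if $f\in\dcl(c)$ then $f\in\dcl(g)$.
\end{lemma}

\begin{proof}
Let $f',f^*$ be conjugates of $f$ over $g$ with $f'\ind_gf^*$. Since
$c\ind_gf$ and $\tp(c/g)$ is Lascar strong, the independence theorem gives
$c'$ with $c'f'\equiv cf\equiv c'f^*$. Hence $V(f',f^*)$. Any two
conjugates of $f$ over $g$ are independent over $g$ from a third one.
\end{proof}

If $(x,f)$ is a bad pair, there is an entourage $U\subseteq U_0$ such that
no element of $\acl(f)$ $U$-locates $f$. We call such a $U$ \emph{bad}. If
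$c$ $U$-locates $f$, then by lemma \ref{local} the classes $\inv(f)$ and
$\cl_\alpha(f)$ are invariant over $c$, so they have traces on $c$.

\begin{lemma}\label{convert}
Let $(x,f)$ be a bad pair, $U$ a bad entourage and $W$ an entourage with
$W\circ W\subseteq U$. Suppose $c\in\mathcal S$ $W$-locates $f$, and let
$f_1$ be the trace of $\inv(f)$ on $c$. Then $(c,f_1)$ is a bad pair and
$\inv(f_1)=\inv(f)$.
\end{lemma}

\begin{proof}
By lemma \ref{locate}, $f_1$ $U$-locates $f$. If $f_1$ were eliminable,
some element of $\acl(f_1)$ would $U$-locate $f$. But
$\acl(f_1)\subseteq\acl(f)$ by lemma \ref{invclosure}, so $(c,f_1)$ is
bad. Now take $f'\equiv_{f_1}f$ with $f'\ind_{f_1}f$. Then $U(f,f')$, so
$f\in\inv(f')$, and $f\in\inv(f_1)$ by (ii).
\end{proof}

\subsection{Configurations}

\begin{definition}
A definable set $Z$ is \emph{$\alpha$-internal} if there are definable
sets $X_1,\dots,X_n$ of rank at most $\alpha$, and a formula
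$\chi(y,z_1,\dots,z_n)$ with parameters and with finitely many solutions
$y$ for each $\bar z$, such that every $y\in Z$ satisfies
$\chi(y,\bar z)$ for some $\bar z\in X_1\times\dots\times X_n$.

A \emph{configuration of level $\alpha$} is a triple $(x,f,Z)$, where
$(x,f)$ is a bad pair, $Z$ is an $\alpha$-internal subset of a
$\emptyset$-definable superrosy set, $x\in Z$ and $x\ind_f\code Z$.
\end{definition}

\begin{lemma}\label{reduce}
If there is a bad pair $(x,f)$ with $x\in\cl_\alpha(f)$, then there is a
configuration of level less than $\alpha$.
\end{lemma}

\begin{proof}
We first make $f$ as large as possible. If there is a non-eliminable
$g\in\dcl(x)$ with $f\in\dcl(g)$ and $g\notin\inv(f)$, replace $f$ by $g$.
In that case $x\nind^{\inv}_fg$, so by lemma \ref{rank}(2) this can be
done only finitely often. Next replace $f$ by the trace of $\inv(f)$ on
$x$. By lemmas \ref{locate} and \ref{convert} this enlarges $f$, keeps the
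pair bad and does not change $\inv(f)$. We still have
$x\in\cl_\alpha(f)$. We now also have $x\ind_f\inv(f)$, and
\begin{equation}\label{maximal}
\text{every $g\in\dcl(x)\setminus\bdd(f)$ with $f\in\dcl(g)$ is
eliminable.}
\end{equation}

Since $f\in\dcl(x)$ is not eliminable, $x\notin\acl(f)$. As
$x\in\cl_\alpha(f)$, it follows that $x$ is not $\alpha$-foreign over $f$.
So there are a model $M$ over $f$ with $x\ind_fM$, and an element $z$ of
an $M$-definable set of rank $\beta<\alpha$, such that $x\nind_Mz$. Let
$e=\Cb(Mz/x)$, so that $x\nind_fe$. Let $\Gamma$ be the bounded set of
conjugates of $e$ over $x$, and let $g$ be the trace of $\bdd(f\Gamma)$ on
$x$. Then $f\in\dcl(g)$ by lemma \ref{locate}, and $g\notin\bdd(f)$
because $x\ind_gfe$. By \eqref{maximal}, $g$ is eliminable, so
$f\in\dcl(\acl(g))$. With $U,W$ as in lemma \ref{convert}, some
$c\in\acl(g)$ therefore $W$-locates $f$. Note that
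$c\in\acl(x)\subseteq\mathcal S$.

For each element of $\Gamma$ take a Morley sequence in a corresponding
conjugate over $x$ of $\tp(Mz/\bdd(x))$, and choose these sequences
independent over $x$. List all their terms as $(M_jz_j)_{j\in J}$ and put
$C=\bigcup_jM_j$. The $M_j$ are independent over $x$ and $M_j\ind_fx$, so
$x\ind_fC$. Also $c\in\acl(f\Gamma)\subseteq\acl(C(z_j)_{j\in J})$. Hence
$c$ lies in a $C$-definable $\beta$-internal set $Z$, which we may take
inside a $\emptyset$-definable superrosy set.

Let $(c,f_1)$ be the bad pair given by lemma \ref{convert}. From
$c\ind_f\code Z$ and $f_1\in\dcl(c)$ we get $c\ind_{ff_1}\code Z$. Since
$c\ind_{f_1}f$, we have $c\ind_{f_1}\code Z$. So $(c,f_1,Z)$ is a
configuration of level $\beta$.
\end{proof}

\begin{theorem}\label{nobad}
There are no bad pairs.
\end{theorem}

\begin{proof}
A bad pair $(x,f)$, with $x$ in the $\emptyset$-definable superrosy set
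$D$, gives a configuration $(x,f,D)$ of level $\rk(D)$. So suppose that
configurations exist. Let $\alpha$ be their least level, and among those
of level $\alpha$ choose $(x,f,Z)$ with $\rk(Z)$ least. Let $n$ be the
number of sets $X_l$ witnessing that $Z$ is $\alpha$-internal. Fix a bad
entourage $U$ and entourages $V,W$ with $V\circ V\subseteq W$ and
$W\circ W\subseteq U$.

Choose an imaginary $m$ with $x\ind_fm$, over which $f$, $Z$ and the
witnesses to internality are defined. To get it, move the parameters of
the witnesses over $\code Z$ so that they are independent from $x$ over
$\code Z$, and add an independent realization of $\tp(x/f)$. Let $F$ be
the trace of $\inv(f)$ on $m$. Then $f\in\dcl(F)$ and $\inv(F)=\inv(f)$.
For a conjugate $a$ of $m$ write $F_a$, $f_a$ and $Z_a$ for the
corresponding conjugates of $F$, $f$ and $Z$.

If $ya\equiv xm\equiv yb$ then $f_a=f_b$, because
$f\in\dcl(x)\cap\dcl(m)$. By compactness there is $\zeta\in\tp(x,m)$ such
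that, for all conjugates $a,b$ of $m$, the formula $\zeta(y,a)$ implies
$y\in Z_a$, and
\begin{equation}\label{trap}
\text{if $\zeta(y,a)\wedge\zeta(y,b)$ is consistent then $V(f_a,f_b)$.}
\end{equation}
In particular every solution of $\zeta(y,a)$ $V$-locates $f_a$. Since
$x\ind_Fm$, the formula $\zeta(y,m)$ does not fork over $F$.

\begin{claim}\label{key}
Let $m_0,\dots,m_{2n+2}$ be realizations of $\tp(m/F)$, independent over
$F$. If $\models\zeta(y,m_i)$ for all $i$, then $y\ind_Fm_i$ for some $i$.
\end{claim}

\begin{proof}
We have $y\in\acl(m_0z_1\dots z_n)$, where each $z_l$ lies in an
$m_0$-definable set of rank at most $\alpha$. For $1\leq j\leq n+1$ put
$b_j=m_{2j-1}m_{2j}$ and $B_j=m_0b_1\dots b_j$, and put $B_0=m_0$. Suppose
\[
z_l\nind^\alpha_{B_{j-1}z_{<l}}b_j .
\]
This is an instance of \th-forking, so $z_l\in\cl_\alpha(B_jz_{<l})$ by
lemmas \ref{rank}(4) and \ref{clalpha}. Hence it occurs for at most one
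$j$ for each $l$, and there is a $j$ for which it occurs for no $l$. By
symmetry and transitivity $b_j\ind^\alpha_{B_{j-1}}y$. Since
$b_j\ind_FB_{j-1}$, we get $y\ind^\alpha_Fb_j$.

Let $g$ be the trace of $\cl_\alpha(f)=\cl_\alpha(F)$ on $y$. There is
$D\subseteq\cl_\alpha(F)$ with $y\ind_{FD}b_j$. Since $g\in\dcl(y)$ and
$y\ind_gFD$, it follows that $y\ind_gb_j$.

We check that $(y,g)$ is a bad pair. We have
$y\in Z_{m_0}\subseteq\mathcal S$, and $g$ $W$-locates $f$ by lemma
\ref{locate}. If $g$ were eliminable, some $c\in\acl(g)$ would $W$-locate
$f$. This $c$ lies in $\acl(y)\subseteq\mathcal S$ and in
$\cl_\alpha(f)$. Lemma \ref{convert} would give a bad pair $(c,f_1)$ with
$c\in\cl_\alpha(f_1)$, and lemma \ref{reduce} a configuration of level
less than $\alpha$. So $g$ is not eliminable.

Write $b_j=m'm''$. If $y\nthind_{m'}m''$, then by lemma \ref{rank}(4) $y$
lies in a $b_j$-definable $Z'\subseteq Z_{m'}$ with $\rk(Z')<\rk(Z)$. Then
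$(y,g,Z')$ is a configuration of level $\alpha$, against the choice of
$Z$. So $m''\ind^{\inv}_{m'}y$. Together with $m''\ind_Fm'$ this gives
$m''\ind^{\inv}_Fy$, and so $m''\ind_Fy$ by lemma \ref{closure}(5).
\end{proof}

We now verify the hypotheses of theorem \ref{pairs}. Condition (a)
follows from \eqref{trap} and lemma \ref{local}. For (b) take $K=2n+3$.
Let $(a_ib_i)$ be a Morley sequence over $F_aF_b$ starting with a generic
pair $(a,b)$, and let $y$ satisfy the first $K$ instances of
$\zeta\wedge\zeta$. Put $G=\bdd(F_aF_b)$, which by (a) is contained in
$\inv(F_a)=\inv(F_b)$. The $a_i$ are independent over $F_a$, so claim
\ref{key} gives $a_i\ind_{F_a}y$ for some $i<K$. By lemma
\ref{closure}(5), $a_i\ind_{F_a}yG$, so $y\ind_Ga_i$. In the same way
$y\ind_Gb_j$ for some $j<K$. Now $a_i\equiv_Ga$, $b_j\equiv_Gb$ and
$a\ind_Gb$. By the independence theorem $\zeta(y,a)\wedge\zeta(y,b)$ does
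not fork over $G$, as required.

Let $c\in\dcl(F)$ be given by theorem \ref{pairs}. If $m'\equiv_cm$, there
is a compatible pair above $(F,F_{m'})$, and so $V(f,f_{m'})$ by
\eqref{trap}. Thus $c$ $V$-locates $f$. But $c$ is an imaginary in
$\inv(f)$, so $c\in\acl(f)$. This contradicts the choice of $U$.
\end{proof}

\subsection{\th-forking inside superrosy sets}

\begin{theorem}\label{main}
Let $T$ be simple, let $A\subseteq B$ and $C$ be sets of imaginaries, and
let $D$ be an $A$-definable set with $\uth(d/A)<\infty$ for all $d\in D$.
Then for every finite tuple $a$ from $D$:
\begin{enumerate}
\item Every hyperimaginary in $\dcl(aB)$ is interdefinable over $B$ with a
set of imaginaries.
\item $a\ind_BC$ if and only if $a\thind_BC$.
\item $\SU(a/B)=\uth(a/B)<\infty$.
\end{enumerate}
\end{theorem}

\begin{proof}
Name $B$ by constants. Then $a\in\mathcal S$, and (1) is theorem
\ref{nobad}. In particular the trace $g$ of $\inv(\emptyset)$ on $a$ is
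eliminable. As $\acl(g)=\acl(\emptyset)$, it is bounded, so
$a\ind\inv(\emptyset)$. Now (2) follows from theorem \ref{char} and lemma
\ref{closure}(5). Since (2) holds for every $B\supseteq A$, the two
foundation ranks in (3) are equal.
\end{proof}

\begin{corollary}
A theory is supersimple if and only if it is simple and superrosy.
\end{corollary}

\begin{proof}
In a simple theory $\uth\leq\SU$. Conversely, if $T$ is simple and
superrosy, apply theorem \ref{main} to each sort.
\end{proof}

\section{\th-forking in Short Theories}

Following \cite{CW}, a theory is \emph{short} if there is no formula
$\phi(\bar x,\bar y)$ with parameters $(b_i)_{i<\omega}$ such that
$\{\phi(\bar x,b_i)\}_{i<\omega}$ is consistent and each
$\phi(\bar x,b_i)$ divides over $b_{<i}$. Supersimple theories and low
simple theories are short.

\subsection{The construction}

\begin{theorem}\label{example}
There is a countable short simple theory $T^*$ with a type
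$p\in S_1(\emptyset)$ such that $\SU(p)=2$ and $\uth(p)=1$. In particular
forking and \th-forking differ in $T^*$.
\end{theorem}

Each element will have a position on one of many copies of the real line.
As in \cite{Che}, which builds on an idea of Hrushovski, the language only
has discrete approximations to differences of positions, and unary
functions list the pairs on which a larger error is allowed. Here the lists
are acyclic, which lets us add witnesses one at a time. Also, an element
gains some tolerance for error when one of its lists shrinks, and this is
what makes the theory short.

Let $\delta_0=1$ and $\delta_{n+1}=\delta_n/(100(n+1))$. The symbols of
\emph{level $n$} are unary functions $s_{n,i}$ for $i\leq n$ and binary
relations $R_{n,r}$ for $r\in\delta_n\mathbb Z$. Put
\[
L_n(x)=\{s_{n,i}(x):i\leq n\}\setminus\{x\},\qquad
\rho_n(x)=1-\frac{|L_n(x)|}{n+1}\in[0,1].
\]
We say that $x,y$ are \emph{$n$-linked} if $y\in L_n(x)$ or $x\in L_n(y)$.

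\begin{definition}
$\mathcal K$ is the class of structures, possibly empty, satisfying the
following conditions for all $n$.
\begin{enumerate}
\item[(K1)] The graph with an edge from $x$ to each
$y\in\bigcup_kL_k(x)$ has no directed cycle.
\item[(K2)] There is an equivalence relation $\sim$, not depending on $n$,
such that $x\sim y$ if and only if $R_{n,r}(x,y)$ for some $r$. This $r$ is
unique. We call it the \emph{label} $\nu_n(x,y)$, and require
$\nu_n(y,x)=-\nu_n(x,y)$.
\item[(K3)] If $x\sim y$ then
\[
|\nu_n(x,y)-\nu_{n+1}(x,y)|\leq(\lambda+\rho_n(x)+\rho_n(y))\,\delta_n,
\]
where $\lambda=8$ if $x,y$ are $n$-linked and $\lambda=1$ otherwise.
\item[(K4)] The limit $t(x,y)=\lim_k\nu_k(x,y)$ satisfies
$t(x,y)+t(y,z)=t(x,z)$ on each $\sim$-class.
\item[(K5)] If $x\sim y\sim z$ and $y,z\in L_n(x)$, then
\[
|\nu_n(x,z)-\nu_n(x,y)-\nu_{n+1}(y,z)|
\leq(12+\rho_n(y)+\rho_n(z))\,\delta_n.
\]
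\end{enumerate}
\end{definition}

Summing (K3) gives
\begin{equation}\label{error}
|\nu_n(x,y)-t(x,y)|\leq11\delta_n.
\end{equation}
The class $\mathcal K$ is universally axiomatizable. Indeed, a label leaves
only finitely many possibilities for the labels of the same pair at the
adjacent levels. Transitivity of $\sim$ and (K4) are expressed by saying
that $R_{n,r}(x,y)\wedge R_{n,r'}(y,z)$ implies $R_{n,r''}(x,z)$ for one of
the finitely many $r''$ with $|r''-r-r'|\leq33\delta_n$.

A label $\nu_n(x,y)$ is \emph{rounded} if it is the multiple of $\delta_n$
nearest to $t(x,y)$, with ties broken towards $0$. If the labels of a pair
at levels $n$ and $n+1$ are both rounded, then (K3) holds for that pair at
level $n$.

\begin{lemma}\label{auto}
Assume (K1)--(K4) and let $x\sim y\sim z$. If $x,y$ are not $n$-linked, or
if $\nu_n(x,y)$ is rounded, then the inequality in (K5) holds. The same is
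true with $z$ in place of $y$.
\end{lemma}

\begin{proof}
The labels $\nu_n(x,y)$, $\nu_n(x,z)$ and $\nu_{n+1}(y,z)$ differ from the
corresponding values of $t$ by at most
\[
(2+\rho_n(y))\delta_n+11\delta_{n+1},\qquad
(9+\rho_n(z))\delta_n+11\delta_{n+1},\qquad 11\delta_{n+1}.
\]
Now use (K4) and $33\delta_{n+1}\leq\delta_n$. The inequality is symmetric
in $y$ and $z$.
\end{proof}

The class $\mathcal K$ has amalgamation. Given $A,B\in\mathcal K$ meeting
in a common substructure $C$, take $A\cup B$ and merge a class of $A$ with
a class of $B$ exactly when they share a point of $C$. Extend $t$ by (K4)
and give all new pairs rounded labels. Conditions (K1) and (K5) hold
because each of their instances lies in the substructure generated by one
element. We call this the \emph{free amalgam}.

\subsection{Quantifier elimination and simplicity}

Let $A,A'\in\mathcal K$ and let $V\subseteq A$ be finite. An injection
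$h:V\to A'$ is an \emph{$m$-approximation} if for all $u,v\in V$ and
$i\leq n\leq m$:
\begin{itemize}
\item $s_{n,i}(u)=v$ implies $s_{n,i}(hu)=hv$, and
$\rho_n(hu)\geq\rho_n(u)$;
\item if $u\sim v$, then $hu\sim hv$ and $\nu_n(hu,hv)=\nu_n(u,v)$;
\item if $u\not\sim v$, then $hu\not\sim hv$ or $|t(hu,hv)|>m$.
\end{itemize}

\begin{lemma}\label{onestep}
Let $x\in A\setminus V$ belong to no $L_n(v)$ with $v\in V$. For every $m$
there is $m'$ such that every $m'$-approximation $h:V\to A'$, for any
$A'\in\mathcal K$, extends to an $m$-approximation of $V\cup\{x\}$ into an
extension of $A'$ in $\mathcal K$.
\end{lemma}

\begin{proof}
Choose $d>\max(m,|V|)$. Let $V_0=\{v\in V:v\sim x\}$, and choose $m'>d$
with $m'>m+|\nu_d(x,v)|+8$ for all $v\in V_0$. Add a new point $x'=hx$ to
$A'$. For $n<d$ put $s_{n,i}(x')=h(s_{n,i}(x))$ if $s_{n,i}(x)\in V$, and
$s_{n,i}(x')=x'$ otherwise. Make $L_d(x')=hV_0$, and $L_n(x')=\emptyset$
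for $n>d$. If $V_0=\emptyset$, put $x'$ in a new class, and we are done.

Otherwise $hV_0$ lies in a single class of $A'$, which $x'$ will join.
Write $t(u,u')=\tau(u')-\tau(u)$ on that class. For $v,w\in V_0$ we have
\begin{equation}\label{permission}
|\nu_d(x,w)-\nu_d(x,v)-\nu_{d+1}(v,w)|
\leq(12+\rho_d(v)+\rho_d(w))\,\delta_d\leq14\delta_d.
\end{equation}
This is (K5) if $v,w\in L_d(x)$. If not, one of them is not $d$-linked to
$x$, and lemma \ref{auto} applies. Since $h$ preserves $\nu_{d+1}$ on
$V_0$, \eqref{error} and \eqref{permission} show that the numbers
$\tau(hv)-\nu_d(x,v)$, for $v\in V_0$, lie in an interval of length
$15\delta_d$. Let $\tau(x')$ be its midpoint. Then
\begin{equation}\label{midpoint}
|\nu_d(x,v)-t(x',hv)|\leq7.5\,\delta_d\qquad(v\in V_0).
\end{equation}
Put $\nu_n(x',hv)=\nu_n(x,v)$ for $v\in V_0$ and $n\leq d$, and round all
other new labels.

Conditions (K1), (K2) and (K4) are clear. For (K3) only the pairs
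$(x',hv)$ with $v\in V_0$, at levels $n\leq d$, need checking. For $n<d$
the inequality is inherited from $A$, since links are kept and the values
of $\rho_n$ have not decreased. For $n=d$ it follows from
\eqref{midpoint}, because $x'$ and $hv$ are $d$-linked.

The only new instances of (K5) are those for $x'$. If $y$ or $z$ is
outside $hV_0$, lemma \ref{auto} applies. If both are in $hV_0$, the
inequality is inherited from $A$ for $n<d$, and follows from
\eqref{permission} for $n=d$. So the extension lies in $\mathcal K$.
Finally, if $v\in V\setminus V_0$ and $hv\sim x'$, then $|t(x',hv)|>m$ by
\eqref{midpoint} and the choice of $m'$.
\end{proof}

We write $\langle A\rangle$ for the substructure generated by $A$.

\begin{lemma}
The theory of $\mathcal K$ has a model completion $T^*$, which is complete
and eliminates quantifiers.
\end{lemma}

\begin{proof}
Suppose $A\in\mathcal K$ and $A\models\phi(\bar a,\bar b)$, with $\phi$
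quantifier-free. Let $V$ consist of $\bar a,\bar b$ and the values of all
subterms of $\phi$. For large $m$, every $m$-approximation of $V$ preserves
$\phi(\bar a,\bar b)$. By (K1) we can enumerate
$V\setminus\langle\bar a\rangle$ so that no element belongs to a list of an
earlier one. None belongs to a list of an element of
$\langle\bar a\rangle$ either. Using lemma \ref{onestep} for each element,
and choosing the bounds from the last to the first, we find $m_0$ such that
every $m_0$-approximation of $V\cap\langle\bar a\rangle$ extends to an
$m$-approximation of $V$.

Name the elements of $V\cap\langle\bar a\rangle$ by terms in $\bar a$.
There is a quantifier-free $\theta$, true of $\bar a$, such that evaluating
these terms at any solution $\bar a'$ of $\theta$ gives an
$m_0$-approximation sending $\bar a$ to $\bar a'$. (For the third clause
use $\neg R_{0,r}$ for $|r|\leq m_0+11$.) So whenever $A'\in\mathcal K$
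satisfies $\theta(\bar a')$, some extension of $A'$ in $\mathcal K$
satisfies $\exists\bar y\,\phi(\bar a',\bar y)$.

The sentences $\forall\bar x(\theta\to\exists\bar y\,\phi)$ obtained in
this way therefore axiomatize the existentially closed members of
$\mathcal K$. Amalgamation gives quantifier elimination, and amalgamation
over the empty structure gives completeness.
\end{proof}

From now on we work in a monster model of $T^*$. For a set $A$ of real
elements let $S(A)$ consist of the elements of $\langle A\rangle$ and their
$\sim$-classes. All functions are unary, so $S(AB)=S(A)\cup S(B)$.

\begin{lemma}\label{forking}
$T^*$ is simple, and for real sets $A\ind_CB$ if and only if
$S(A)\cap S(B)\subseteq S(C)$.
\end{lemma}

\begin{proof}
By \cite{KP} it suffices to check that the relation on the right is
invariant, symmetric and transitive, has finite character, local character
and extension, and satisfies the independence theorem over models.
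Extension comes from free amalgams, and all the rest but the independence
theorem is immediate.

For the independence theorem over $M$ we are given structures $A,B,D$ which
pairwise meet in $M$, with structures in $\mathcal K$ on their pairwise
unions. In each union, a class meeting both sides meets $M$. Every pair of
points lies in one of these unions, so they define a structure on
$A\cup B\cup D$. If $x\sim y\sim z$, either the three points lie in one of
$A,B,D$, or they are all equivalent to some $u\in M$. In the second case
$x\sim z$, and $t$ is determined on the three points by $t(u,\cdot)$. So
(K2) and (K4) hold. Each instance of the other conditions lies in a
pairwise union. Hence the structure is in $\mathcal K$, and we embed it in
the monster model over $A\cup B$.
\end{proof}

\subsection{Shortness}

\begin{lemma}
$T^*$ is short.
\end{lemma}

\begin{proof}
Let $\phi(\bar x,\bar y)$ be quantifier-free, with symbols of level at most
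$m$ and with $k$ subterms, counting all the variables. Suppose
$\models\phi(\bar c,b_i)$ for all $i<\omega$. We find an $i$ such that
$\phi(\bar x,b_i)$ does not fork over $b_{<i}$.

Let $C_0$ be the set of values at $\bar c$ of the subterms in $\bar x$. For
$x\in C_0$, if $\bigcup_{n>m}L_n(x)$ has more than $k$ elements, choose a
finite $d(x)$ such that $\bigcup_{m<n\leq d(x)}L_n(x)$ already does.
Otherwise put $d(x)=\infty$. The set
\[
C=C_0\cup\bigcup_{x\in C_0}\ \bigcup_{n\leq d(x)}L_n(x)
\]
is finite. So there is an $i$ such that, for $B=\langle b_{<i}\rangle$ and
$D=\langle b_{\leq i}\rangle$, we have $C\cap D\subseteq B$, and every
class meeting both $C$ and $D$ meets $B$.

Let $V$ be the set of values of the subterms of $\phi(\bar c,b_i)$, and let
$X=V\setminus D\subseteq C_0$. Since $|V|\leq k$, for each $x\in X$ with
$d(x)<\infty$ there is a level $\ell(x)$ with $m<\ell(x)\leq d(x)$ and
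$L_{\ell(x)}(x)\not\subseteq V$. For all other elements of $V$ put
$\ell=\infty$.

We define a new structure $D'$ on the set $D\cup X$. We keep $\sim$, $t$
and the structure on $D$. For $x\in X$ we keep the value $s_{n,i'}(x)$ if it
lies in $V$ and $n\leq\ell(x)$, and otherwise change it to $x$. For a pair
$x\sim y$ not contained in $D$, we keep $\nu_n(x,y)$ if $x,y\in V$ and
$n\leq\min(\ell(x),\ell(y))$, and otherwise round it.

No value of $\rho_n$ decreases. Moreover, for $n=\ell(x)$ the quantity
$\rho_n(x)\delta_n$ increases by at least
$\delta_n/(n+1)=100\delta_{n+1}$. By \eqref{error}, rounding a label of
level $n+1$ changes it by at most $12\delta_{n+1}$, so this gain covers the
change.

We check that $D'\in\mathcal K$. Conditions (K1), (K2) and (K4) are clear.
For (K3) it suffices to consider $x,y\in V$ and
$n\leq\min(\ell(x),\ell(y))$. An $n$-link between them is kept, and so is
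$\nu_n(x,y)$. The label $\nu_{n+1}(x,y)$ changes only if $n=\ell(x)$ or
$n=\ell(y)$, and then the gain covers it. For (K5) let $x\in X$ and let
$y,z$ be in its new list of level $n$, so that $y,z\in V$ and
$n\leq\ell(x)$. If $n>\ell(y)$ or $n>\ell(z)$, lemma \ref{auto} applies.
Otherwise $\nu_n(x,y)$ and $\nu_n(x,z)$ are kept. The label
$\nu_{n+1}(y,z)$ changes only if $n=\ell(y)$ or $n=\ell(z)$, and again the
gain covers it.

Since $\ell>m$ everywhere, $D'\models\phi(\bar c,b_i)$. The new lists of
elements of $X$ lie in $C\cap V\subseteq X\cup B$. So $X\cup B$ is a
substructure of $D'$, and it contains $\bar c$. It meets $D$ in $B$, and
every class meeting both $X$ and $D$ meets $B$. Embed $D'$ in the monster
model over $D$. By lemma \ref{forking}, the image of $\bar c$ is a solution
of $\phi(\bar x,b_i)$ independent from $b_i$ over $b_{<i}$.
\end{proof}

\subsection{The two ranks}

Let $p$ be the type of an element $a$ all of whose lists are empty. Let $e$
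be the \emph{position} of $a$, that is, its class under the equivalence
relation ``$x\sim y$ and $t(x,y)=0$''. By \eqref{error} this relation is
type-defined by the formulas $|\nu_n(x,y)|\leq12\delta_n$, $n<\omega$.
There are unboundedly many classes containing realizations of $p$, so
$e\notin\bdd(\emptyset)$.

\begin{lemma}\label{position}
$e$ is invisible over $\emptyset$.
\end{lemma}

\begin{proof}
Let $M$ be a model and $c\in\acl(eM)$. We must show $c\in M$. Replacing $c$
by the code of its finite orbit over $eM$, we may assume $c\in\dcl(eM)$. If
the class of $a$ meets $M$ then $e\in\dcl(M)$, and we are done.

Otherwise $q=\tp(a/M)$ is determined by $p$ and by the fact that the class
misses $M$. Write $c=h(a)$ with $h$ an $M$-definable function. Then $h$
agrees on realizations of $q$ with the same position. By compactness and
\eqref{error}, there is $n$ such that $h(a')=h(a'')$ whenever
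$a',a''\models q$, $a'\sim a''$ and $|t(a',a'')|\leq\delta_n$. Every
position in the class of $a$ is occupied by a realization of $q$, as we can
add a point there with empty lists and rounded labels. Hence $h(a')=h(a)$
for realizations $a'$ of $q$ with $t(a,a')$ arbitrarily large. By
compactness this holds for some $a'\models q$ with $a'\not\sim a$.

All pairs of inequivalent realizations of $q$ have the same type over $M$,
and any two realizations are inequivalent to a third. So $h$ is constant on
$q$, and $c\in M$.
\end{proof}

\begin{proof}[Proof of theorem \ref{example}]
We have shown that $T^*$ is simple and short. The set $S(a)$ consists of
$a$ and its class, so $\SU(p)=2$ by lemma \ref{forking}.

Let $B$ be a set of imaginaries with $a\notin\acl(B)$, and take a model
$M\supseteq B$ with $a\notin M$. If the class of $a$ misses $M$, then
$a\ind M$. Otherwise $e\in\dcl(M)$ and $\SU(a/M)=1$. Since $a\nind e$ we
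have $\SU(a/e)\leq1$, so $a\ind_eM$. In both cases $a\thind M$, by lemma
\ref{position} and theorem \ref{char}. Thus every \th-forking extension of
$p$ is algebraic, and $\uth(p)=1$.
\end{proof}

\end{document}
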